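\documentclass[pre,onecolumn,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Cm}{C_\mathrm{meta,av}}

\begin{document}
\title{A power law for the ground state metastate of the two-dimensional
Ising spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ground state of the two-dimensional Gaussian Ising spin glass
forgets distant bonds at a power-law rate. With free boundaries, redrawing all
bonds outside a square of size $M$ changes a central nearest-neighbor
correlation with probability at most $CM^{-\lambda}$, where $\lambda>0$,
uniformly in the size of the system. A bound of the same form holds for periodic
boundaries. We also show that critical droplets have a power-law bound on their
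size, and that even the worst boundary condition, chosen after seeing the bonds,
changes only a polynomially small fraction of the nearest-neighbor correlations.
The proofs use an exact identity in law between the ground state matching
problem and a local cycle-contraction process.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about the Edwards-Anderson spin glass \cite{EA} is whether its
state in a given region is fixed by the bonds nearby. The droplet picture
\cite{FH} says that it is, while replica symmetry breaking \cite{Parisi} leads
to many states, selected by remote details of the sample. The metastate
\cite{AW,NS97} makes the question precise. In the version of Aizenman and Wehr,
one keeps the bonds in an inner region of size $M$, redraws the others, and
watches the correlations at the center.

In two dimensions, numerical work has long favored a single pair of ground
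states \cite{PY,Middleton}. Hartmann and Young \cite{HY} measured the metastate
directly in squares of size $L=2M$ with free boundaries. They found that the
influence of the outer bonds decays as a power of $L$, with exponent
$0.70\pm0.02$, and suggested that the exponent is $2-d_\mathrm{f}$, where
$d_\mathrm{f}$ is the fractal dimension of domain walls.

The rigorous results in favor of a single state have been qualitative. Newman
and Stein showed that two ground states from the periodic metastate differ by at
most one domain wall \cite{NS01}, and Arguin, Damron, Newman and Stein proved
uniqueness for a half-plane metastate \cite{ADNS}. More recently, Newman and
Stein gave an argument that the periodic metastate of the full plane is
supported on a single pair \cite{NS25}. It relies on translation covariance and
provides no rate. For the critical droplet, the excitation triggered by varying
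one bond, their results say that the boundary is either finite or of zero
density \cite{NS25,NS26}. The known quantitative bound goes in the other
direction: Chatterjee \cite{Chatterjee} proved that some boundary condition
changes the central correlation with probability at least of order $1/L$.

Here we prove a power-law upper bound for the quantity measured in
Ref.~\cite{HY}, in the same geometry and for any ratio $L/M$. We also obtain
power-law bounds for periodic boundaries and for critical droplets. None of the
results just quoted is used. The main step is to generate the bonds and the
ground state together from a local process that contracts cycles. This process
forms circuits at every scale, and a single circuit confines the critical
droplet of a bond inside it.

Section~\ref{sec:method} introduces the model and its representation by cycle
contraction. The theorems are stated and proved in Sec.~\ref{sec:results}, and
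Sec.~\ref{sec:conclusions} discusses what remains open.

\section{The Method}
\label{sec:method}

\subsection{The model}

On a rectangle $\Lambda$ of the square lattice we take
\begin{equation}
\mathcal H=-\sum_{\langle ij\rangle}J_{ij}S_iS_j ,\qquad S_i=\pm1,
\end{equation}
with independent standard Gaussian $J_{ij}$. Boundaries are free unless we say
otherwise. For a bond $e=\langle ij\rangle$, let $s_e^\Lambda$ be the value of
$S_iS_j$ in the almost surely unique ground state pair. When $\Lambda$ is an
$L\times L$ square and $e$ is a bond of its central plaquette, the metastate
average of Ref.~\cite{HY} is
\begin{equation}
\Cm(M,L)=\EE\,\Bigl|\,\EE\bigl[s_e^\Lambda\bigm|
\text{bonds of the central $M\times M$ square}\bigr]\Bigr| .
\end{equation}
Throughout, $C$ denotes an absolute constant that may change from line to line.

\subsection{Ground states as joins}

Let $G$ be a finite connected graph with vertex set $V$ and edge weights $J_e$.
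Multiple edges are allowed, but self-loops are not. The boundary $\partial F$ of
an edge set $F$ is its set of vertices of odd degree. For $B\subset V$ of even
size, let $F(B)$ minimize $\sum_{e\in F}J_e$ subject to $\partial F=B$, and let
$f(B)$ be the minimum. For independent continuous weights the minimizers are
almost surely unique. If $G$ is the planar dual of $\Lambda$, then
$F(\emptyset)$ is the set of bonds with $s_e^\Lambda=-1$. This is the usual
matching formulation \cite{Bieche}.

For an edge $e=uv$ define, \emph{in the graph $G-e$},
\begin{equation}
b=f(\{u,v\})-f(\emptyset),\qquad \Gamma=F(\{u,v\})\sd F(\emptyset),
\label{cavity}
\end{equation}
where $\sd$ is the symmetric difference. The set $\Gamma$ contains no cycle,
since switching a cycle in both minimizers would preserve their total weight,
contrary to uniqueness. So $\Gamma$ is a simple path from $u$ to $v$. In the
spin glass, $\Gamma\cup\{e\}$ bounds the critical droplet of $e$, and
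\begin{equation}
s_e^\Lambda=\operatorname{sign}(J_e+b).
\label{sign}
\end{equation}

We make two reductions. First, reversing the weights on an edge set $A$ replaces
$F(B)$ by $F(B\sd\partial A)\sd A$, and $f(B)$ by $f(B\sd\partial A)$ plus a
constant. Take $A$ to be the set of negative edges. For independent symmetric
weights, $\partial A$ is a uniform even set, independent of $c_e=|J_e|$.
Therefore
\begin{equation}
\bigl(f(B\sd\{x,x'\})-f(B),\ F(B\sd\{x,x'\})\sd F(B)\bigr)
\overset{\rm law}{=}\bigl(g(x)-g(x'),\ F_x\sd F_{x'}\bigr).
\label{gauge}
\end{equation}
Here $F_z$ is the edge set of least $c$-weight with boundary $T\sd\{z\}$, its
weight is $g(z)$, and $T\subset V$ is a uniform set of odd size, independent of
$c$.

Second, we replace a Gaussian edge of variance $\sigma^2$ by a path of $N$ edges
with independent symmetric weights, whose absolute values are exponential of
rate $\sqrt{2N}/\sigma$. An edge set whose boundary consists of original
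vertices uses all of the path or none of it, so only the total weight of the
path matters. By the central limit theorem and uniqueness of minimizers, the
joint law of the $f(B)$ and $F(B)$ converges to the Gaussian one as
$N\to\infty$. It is thus enough to prove estimates for exponential $c_e$ that
are uniform in $N$.

\subsection{Cycle contraction}

We use the contraction stage of the Chu-Liu-Edmonds algorithm for directed
spanning trees \cite{CLE}, whose random version was studied by Ray and Sen
\cite{RS}. Give each oriented edge $uv$ an independent exponential label
$U_{uv}$ of rate $r_{uv}$. Except in the proof of Lemma~\ref{lem:gauss}, both
orientations of an edge $e$ have the same rate $r_e$.

Initially each vertex is a \emph{cluster}. When a cluster $D\ne V$ is formed,
let $y_D$ be the smallest current label of an edge leaving $D$. Call that edge
the \emph{arrow} of $D$, and subtract $y_D$ from the labels of all edges leaving
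$D$. Whenever the arrows of some current clusters form a directed cycle, merge
these clusters into a new one, of which they are the \emph{children}. Continue
until $V$ is formed. A cycle of length two may use one edge in both directions,
and we then call the edge \emph{doubled}.

Distinct cycles are disjoint and their mergers commute, so the resulting nested
family of clusters does not depend on the order of the mergers. Clusters are
connected. Whether a set $D$ is a cluster, and if so which edge is its arrow,
depends only on the labels of edges that start in $D$.

Define the \emph{load} of an oriented edge by
$\ell_{uv}=\sum_{D:\,u\in D,\,v\notin D}y_D$. A given family of clusters and
arrows occurs with given values $y_D>0$ exactly when $U_{uv}=\ell_{uv}$ on
arrows and $U_{uv}>\ell_{uv}$ elsewhere. The map from the $y_D$ to the labels of
the arrows is triangular with unit diagonal. Hence the outcome has density
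\begin{equation}
\prod_{\text{arrows }uv}r_{uv}\;
\exp\Bigl(-\sum_{\text{oriented }uv}r_{uv}\ell_{uv}\Bigr)\prod_D dy_D .
\label{density}
\end{equation}

\subsection{An identity in law}

We now construct $(c,T)$ from this outcome. In each contracted cycle that is not
a doubled edge, mark the edges \emph{long} or \emph{short}, uniformly among the
markings with an odd number of long edges. Doubled edges count as short, and
edges without arrows are unmarked. For an edge with loads $\ell,\ell'$, define
$c_e$ and an auxiliary variable $\eta_e$ by
\begin{equation}
\begin{array}{l|l|l}
\text{edge} & c_e & \eta_e\\ \hline
\text{unmarked} & \ell+\ell'+\epsilon_e & \epsilon'_e\\
\text{long} & \ell+\ell' & \epsilon'_e\\
\text{short, not doubled} & |\ell-\ell'| & \min(\ell,\ell')+\epsilon'_e\\
\text{doubled} & |\ell-\ell'| & \min(\ell,\ell')
\end{array}
\label{table}
\end{equation}
where $\epsilon_e$ and $\epsilon'_e$ are independent exponentials of rates $r_e$
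and $2r_e$. To obtain $T$, start from $V$ and, for each short edge $uv$ with
$\ell_{vu}<\ell_{uv}$, toggle the membership of $v$.

The minimizers for $(c,T)$ are explicit. Split each short edge $uv$ at a new
midpoint, giving the half at $u$ weight $\ell_{uv}$ and the half at $v$ weight
$\ell_{vu}$. Let $D^*$ consist of $D$ and the midpoints of the short edges with
both ends in $D$. An edge set with boundary $V^*\setminus\{z\}$ uses exactly one
half of each short edge. Count the original edge as used when its heavier half
is used. This is a bijection onto the edge sets of $G$ with boundary
$T\sd\{z\}$, and it changes the weight by a constant.

For $z\in D$ we define an edge set $F(D,z)$ with boundary $D^*\setminus\{z\}$.
It is empty if $D=\{z\}$. Otherwise the children of $D$ and the midpoints on its
cycle form a cyclic sequence of odd length. Delete the child containing $z$, and
pair off the remaining terms consecutively, using the edges or half-edges
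between them. For each child $D_i$ add $F(D_i,z_i)$, where $z_i$ is $z$ if
$z\in D_i$, and otherwise is the end in $D_i$ of its pairing edge.

By induction every $D^*$ has odd size, and hence so has $T$. Any edge set with
boundary $V^*\setminus\{z\}$ must cross the cut around $D^*$ whenever
$z\notin D$. Each edge or half-edge weighs at least the sum of $y_D$ over the
cuts it crosses, with equality for marked edges. Every such edge set therefore
weighs at least $\sum_{D\not\ni z}y_D$. By induction again, $F(V,z)$ uses only
marked edges, crosses each cut with $z\notin D$ once, and crosses no other. It
is thus the minimizer $F_z$, and
\begin{equation}
g(z)=\text{const}-\sum_{D\ni z}y_D .
\label{g}
\end{equation}
This is the odd-cut certificate of Edmonds and Johnson \cite{EJ}. The relation
between such cuts and the level sets of $g$ is due to Seb\H{o} \cite{Sebo}. The
new point is that the instance we have built has exactly the right law.

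\begin{lemma}\label{lem:law}
The $c_e$ are independent exponentials of rates $r_e$, and $T$ is an independent
uniform odd subset of $V$.
\end{lemma}

\begin{proof}
We first show that $(c,\eta,T)$ determines the clusters, the marks, the
unoriented cycles and the $y_D$. It determines $g$. Define the height of a
cluster by
\[
H(D)=g(z)+\sum_{D':\,z\in D'\subsetneq D}y_{D'},
\]
which by Eq.~\eqref{g} is the same for all $z\in D$. Almost surely, distinct
clusters with more than one vertex have distinct heights. If $D_e$ is the
smallest cluster containing both ends of $e=uv$, then $\ell_{uv}=H(D_e)-g(u)$.
Hence $e$ is short exactly when $c_e=|g(u)-g(v)|$. Put
\[
H_e=\begin{cases}\max(g(u),g(v))+\eta_e & \text{if $e$ is short},\\
\tfrac12\,(g(u)+g(v)+c_e)&\text{otherwise}.\end{cases}
\]
By Eq.~\eqref{table}, $H_e=H(D_e)$ for long and doubled edges, and $H_e>H(D_e)$
for all others.

Now recover the mergers in order of height. The next height is the least $H_e$
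among edges joining different current clusters. The edges attaining it are
either one doubled edge or the long edges of the next cycle. In the second case
the rest of that cycle is determined, because short edges contain no cycle on
the current clusters. To see this, suppose they did, and take the smallest
cluster containing that cycle. The edges of the cycle that join different
children would have to make up the whole contracted cycle of this cluster. That
is impossible for a doubled edge, and every other contracted cycle has a long
edge. Finally, the $y_D$ are differences of heights.

Next we compute the density. For each edge, multiply its factors in
Eq.~\eqref{density} by the densities of the extra exponentials it uses in
Eq.~\eqref{table}. Since $\ell+\ell'=|\ell-\ell'|+2\min(\ell,\ell')$, the result
in the first three rows is
\[
p_e=r_e e^{-r_ec_e}\cdot 2r_e e^{-2r_e\eta_e},
\]
and in the last row it is $p_e/2$. The change of variables to $(c,\eta)$ is
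block triangular, with one block for the children of each cluster. For a doubled
edge the block has absolute determinant $1$. For any other cycle, of length $k$,
its rows are $y_i+y_{i+1}$ for long edges and $\pm(y_i-y_{i+1})$ for short ones.
The absolute determinant is $1-(-1)^{\#\text{long}}=2$. Such a cycle has two
orientations with the same output, and its marking has probability $2^{1-k}$.

In every case, then, a merger of $k$ children contributes a factor $2^{1-k}$.
The numbers $k-1$ sum to $|V|-1$. By the first part of the proof no output
arises in any further way, so the density of $(c,\eta,T)$ is at most
$2^{1-|V|}\prod_ep_e$. This bound is itself a probability density, so equality
holds almost everywhere.
\end{proof}

As a first application we bound the energy of a pair of defects. The argument is
a zero-temperature analog of the time reversal used by Sabot for Dirichlet
environments \cite{Sabot}.

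\begin{lemma}\label{lem:gauss}
Let the $J_e$ be independent centered Gaussians of variances $\sigma_e^2$, and
let $\varphi$ be a unit flow from $x$ to $x'$. For every even $B$ and real
$\beta$,
\[
\EE\,e^{\beta[f(B\sd\{x,x'\})-f(B)]}\le
\exp\Bigl(\tfrac12\beta^2\sum_e\sigma_e^2\varphi_e^2\Bigr).
\]
\end{lemma}

\begin{proof}
Consider first exponential $c_e$, with $\kappa_{uv}=\beta\varphi_{uv}/r_e$ of
modulus less than $1$. By Eq.~\eqref{g},
\[
\sum_{uv}\varphi_{uv}\ell_{uv}=\sum_Dy_D(1_{x\in D}-1_{x'\in D})=g(x')-g(x).
\]
The density \eqref{density} with rates $r_e+\beta\varphi_{uv}$ has total mass
$1$, which means that
\[
\EE\Bigl[e^{\beta(g(x)-g(x'))}\prod_{\text{arrows}}(1+\kappa_{uv})\Bigr]=1 .
\]
Reversing all arrows preserves the law and $g$, and changes the sign of each
$\kappa_{uv}$. Average the two identities and bound the arithmetic mean of the
two products below by their geometric mean. An edge carries at most two arrows,
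so $\EE\,e^{\beta(g(x)-g(x'))}\le\prod_e(1-\kappa_e^2)^{-1}$. On the subdivided
graph the right side is $\prod_e(1-\beta^2\sigma_e^2\varphi_e^2/2N)^{-N}$. Let
$N\to\infty$, using Eq.~\eqref{gauge} and Fatou's lemma.
\end{proof}

\section{Results}
\label{sec:results}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is $\lambda\in(0,1)$ with the following property. Let $\Delta$ be an
$m\times m$ square and $e$ a bond of $\Delta$ at distance at least $m/4$ from
its boundary. For every rectangle $\Lambda$ containing $\Delta$ in its interior,
\begin{equation}
\PP(s_e^\Lambda\ne s_e^\Delta)\le Cm^{-\lambda}.
\label{local}
\end{equation}
Consequently, for all $L\ge M+2$,
\begin{equation}
1-\Cm(M,L)\le CM^{-\lambda}.
\label{main}
\end{equation}
Moreover $1-\Cm(M,L)$ converges as $L\to\infty$, and the limit is at least
$1/(16M)$.
\end{theorem}

By a union bound, the whole spin pattern in a central window of size
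$M^{\lambda/4}$ agrees, up to a global flip, with the ground state of the
isolated inner region, except with probability $CM^{-\lambda/2}$. We deduce
Theorem~\ref{thm:main} from a bound on critical droplets that holds whatever the
graph looks like far away.

\begin{theorem}\label{thm:droplet}
There is $\alpha>0$ with the following property. Suppose $G$ coincides with the
square lattice within distance $R\ge2$ of a vertex $u$, the vertices there
having no other edges. Let the weights be independent centered Gaussians, of
variance $1$ on the edges at these vertices and of any positive variances
elsewhere. For an edge $e=uv$, the path $\Gamma$ of Eq.~\eqref{cavity} leaves
the disk of radius $R$ about $u$ with probability at most $CR^{-\alpha}$.
\end{theorem}

Finally we treat other boundary conditions.

\begin{theorem}\label{thm:all}
In an $L\times L$ square $\Lambda$, let $\delta(\tau)$ be the fraction of bonds
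on which the ground state with boundary spins $\tau$ has
$S_iS_j\ne s^\Lambda_{ij}$. Then
\[
\EE\max_\tau\delta(\tau)\le CL^{-\lambda/7}.
\]
With periodic boundaries, $1-\Cm(M,L)\le CM^{-\lambda/7}$ for all $L\ge M$.
\end{theorem}

\subsection{Circuits at every scale}

In this subsection we run the contraction, with equal rates, on a sufficiently
large piece of the square lattice with each edge subdivided into $N$ parts. All
constants are independent of $N$. We identify the plane with $\mathbb C$ and
call the original vertices \emph{lattice points}.

The \emph{exploration} from a vertex, the loop contracting walk of
Ref.~\cite{RS}, keeps a list of clusters, each pointing into the next. It starts
with that vertex alone and repeatedly follows the arrow of the last cluster. If
the arrow leads to a new vertex, that vertex is appended to the list. If it
leads into the list, the resulting cycle is merged. Let $X(0),X(1),\ldots$ be
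the vertices in order of discovery. The sequence $X[0,t]$ forms a connected set,
and it is determined by the labels of edges starting in $X[0,t)$.

A \emph{chain} is a union of disjoint clusters, each pointing into the next,
with the last pointing to an outside vertex, the \emph{tip}. Thus $X[0,t)$ is a
chain with tip $X(t)$. We will use the following property.
\begin{quote}
$(*)$ After an exploration first enters a chain, it discovers only vertices of
that chain until it reaches the tip.
\end{quote}
Indeed, the arrows of all proper subclusters of a cluster $D$ end in $D$. So an
exploration that enters $D$ stays there until $D$ is formed, and then follows
the arrow of $D$.

We first show that an exploration can run straight. As in Wilson's algorithm
\cite{Wilson}, we attach explorations to one another in a convenient order.

\begin{lemma}\label{lem:straight}
There are constants $p>0$ and $K$ such that for each $s\ge100$ there is a
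lattice vector $v$, with $100s\le|v|\le Ks$, for which the following holds. With
probability at least $p$, the exploration from $0$ comes within $|v|/100$ of $v$
before it leaves the $|v|/100$-neighborhood of the segment $[0,v]$.
\end{lemma}

\begin{proof}
Let $X$ be the exploration from $0$, stopped at the first lattice point $\omega$
with $|\omega|\ge s$. It stays within $s+1$ of $0$. Among $100$ equally spaced
points on the circle of radius $s$, there is a point $w$ with
$\PP(|\omega-w|\le s/10)\ge1/100$.

Choose points $z_0=0,z_1,\ldots,z_n$ independently of the labels, as follows.
Take $\rho_k$ uniform in $\{1,\mathrm i\}$, and then take $z_k$ uniform among
the lattice points within $0.4s$ of $z_{k-1}-\rho_kw$. There are at most $s^2$
such points. Let $A_0=X\setminus\{\omega\}$. For $k\ge1$, run the exploration
from $z_k$ until it meets $A_0\cup\dots\cup A_{k-1}$, and let $A_k$ be the set
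discovered before that moment, which may be empty. Step $k$ \emph{succeeds} if
the meeting occurs no later than the discovery of the first lattice point at
distance at least $s$ from $z_k$.

We claim that, given success so far, step $k$ succeeds with probability at least
$10^{-5}$. Until the meeting it reads only fresh labels, so we may represent it
as $z_k+\rho_kX'$, with $X'$ an independent copy of $X$ ending at $\omega'$. The
earlier sets have a connected union, which contains a lattice path $P$ from
$z_{k-1}$, stopped on first reaching distance $s/10$. Likewise $X'$ contains
such a path $Q$ from $\omega'$. Let $a$ and $a'$ be their end-to-end vectors.
For one $\rho\in\{1,\mathrm i\}$ we have $|\det(a,\rho a')|\ge s^2/200$.

By planarity, the periodic extensions of $P$ and of any lattice translate of
$\rho Q$ share a lattice point. The difference set $P-\rho Q$ therefore meets
every coset of $\mathbb Za+\mathbb Z\rho a'$, and so has at least $s^2/200$
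points. If $|\omega'-w|\le s/10$, all of them lie within $0.4s$ of
$z_{k-1}-\rho w$. The step succeeds when $\rho_k=\rho$ and $z_k\in P-\rho Q$.
This has probability at least $\frac1{100}\cdot\frac12\cdot\frac1{200}$, which
proves the claim.

We can therefore fix a deterministic sequence $(z_k)$ for which all steps
succeed with probability at least $p=10^{-5n}$. Each step has length at most
$1.4s$ and advances at least $0.3s$ in the direction $-(1+\mathrm i)w$, so
\begin{equation}
0.3s\,(j-i)\le|z_j-z_i|\le1.4s\,(j-i)\qquad(i<j).
\label{stair}
\end{equation}

Such a sequence has a nearly straight piece. Put $\varepsilon=10^{-5}$ and
$n=2^l10^5$, where $l$ is a fixed integer with $(1+\varepsilon)^l>10$. Let
\[
\Phi(t)=\max_{i<j}\frac{|z_j-z_i|}{j-i+t}.
\]
For $0\le t\le n$ we have $0.15s\le\Phi(t)\le1.4s$. Hence
$\Phi(t)\le(1+\varepsilon)\Phi(2t)$ for some $t\in[10^5,n/2]$. Let $i<j$ attain
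$\Phi(2t)$, and put $d=|z_j-z_i|$, so that $d\ge3\cdot10^4s$. For $i<k<j$,
\[
|z_k-z_i|+|z_j-z_k|\le\Phi(t)(j-i+2t)\le(1+\varepsilon)d .
\]
It follows that $z_k$ is within $d/400$ of the segment $[z_i,z_j]$.

Suppose all steps succeed. By $(*)$, the exploration from $z_j$ passes through
sets $A_k$ of decreasing index. Until it first enters some $A_h$ with $h\le i$,
it stays within $d/400+s+1$ of the segment. The point of entry is within $s+1$
of $z_h$ and of some $z_k$ with $k>i$. By Eq.~\eqref{stair}, $k-h\le10$, so this
point is within $16s$ of $z_i$. The lemma follows by translation, with
$v=z_i-z_j$ and $K=1.4n$.
\end{proof}

\begin{lemma}\label{lem:ring}
For $s\ge100$, with probability at least $p^4$, some cluster lies in the annulus
$s/5\le|z|\le Ks$ and contains a circuit around $0$.
\end{lemma}

\begin{proof}
Take $v$ from Lemma~\ref{lem:straight} and put $d=|v|$. For $k$ modulo $4$, let
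$\Omega_k$ be the $d/50$-neighborhood of the segment from
$\mathrm i^k(-\frac12-\frac{\mathrm i}4)v$ to
$\mathrm i^k(\frac12-\frac{\mathrm i}4)v$. These four tubes lie in the annulus
and form a pinwheel. The second half of $\Omega_k$ crosses the first half of
$\Omega_{k+1}$, and opposite tubes are disjoint. Let $X_k$ be the exploration
from a lattice point nearest to the start of the $k$th segment.

Call $(t_0,\ldots,t_3)$ \emph{closing} if the sets $A_k=X_k[0,t_k)$ are disjoint
and, for each $k$,
\[
X_k[0,t_k]\subset\Omega_k,\qquad X_k(t_k)\in A_{k+1}.
\]
In that case the final parts of the four chains form a directed cycle of
clusters, so their union is a cluster. It contains a closed walk through the
four tubes in order, and hence a circuit around $0$. It remains to show that a
closing quadruple exists with probability at least $p^4$.

Suppose first that the $X_k$ use four independent sets of labels. With
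probability at least $p^4$, each $X_k$ comes within $d/50$ of the end of its
segment, at a time $t_k^+$, without leaving $\Omega_k$. Let $t_k^-$ be the first
time it passes the middle of the tube, and let $I_k$ be the set of integers in
$[t_k^-,t_k^+]$. For $t\in I_{k+1}$, let $h_k(t)$ be the first time that $X_k$
visits $X_{k+1}[0,t)$. By planarity $h_k(t)\in I_k$, and $h_k$ is nonincreasing.
Thus $h_0\circ h_1\circ h_2\circ h_3$ is a nondecreasing map of the finite set
$I_0$ to itself. It has a fixed point, which gives a closing quadruple. The
expected number of closing quadruples is therefore at least $p^4$.

This expectation is unchanged when the explorations share one set of labels.
Indeed, for prescribed sequences $X_k[0,t_k]$ with disjoint $A_k$, the four
events depend on disjoint sets of labels.

Finally, with shared labels there is at most one closing quadruple. Suppose
$(t_k)$ and $(t'_k)$ are both closing and $t_k<t'_k$ for some $k$. The vertex
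$x=X_k(t_k)$ lies in $A_{k+1}$. It also lies in $A'_k$, so it is in neither
$A'_{k+1}$ nor $A'_{k+2}$. Hence $X_{k+1}$ discovers $x$ after entering the
chain $A'_{k+2}$ and before time $t_{k+1}$. By $(*)$ it has by then reached the
tip of $A'_{k+2}$, which lies in $\Omega_{k+3}$. This contradicts
$X_{k+1}[0,t_{k+1}]\subset\Omega_{k+1}$. So the probability that a closing
quadruple exists equals the expected number of them.
\end{proof}

\subsection{Critical droplets}

\begin{proof}[Proof of Theorem~\ref{thm:droplet}]
Put $u$ at the origin, subdivide $G-e$, and run the contraction on it. The
annuli of Lemma~\ref{lem:ring} with $s=100(6K)^j$, $j=0,1,\ldots$, are disjoint.
The event in that lemma depends only on labels of edges starting in the annulus,
so these events are independent. Hence, except with probability $CR^{-\alpha}$,
some cluster $W$ in the disk of radius $R$ contains a circuit around $u$ and
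$v$.

Let $\widehat W$ consist of $W$ and all vertices inside this circuit. By
Eq.~\eqref{gauge}, Lemma~\ref{lem:law} and the limit $N\to\infty$, it suffices
to show that $F(V,u)$ and $F(V,v)$ differ only on edges with both ends in
$\widehat W$.

Let $W=W_0\subset W_1\subset\dots\subset V$ be the successive clusters
containing $W$. We prove by induction that, for all $z,z'\in W_j\cap\widehat W$,
the sets $F(W_j,z)$ and $F(W_j,z')$ differ only on such edges. This is clear for
$j=0$. The set $W_{j+1}\setminus W_j$ is a union of consecutive children on a
cycle, so it is connected. It avoids the circuit, and so lies wholly outside or
wholly inside it. Take $z,z'\in W_{j+1}\cap\widehat W$.

If $W_{j+1}\setminus W_j$ lies outside, then $z,z'\in W_j$. The two recursions
make the same choices except within $W_j$, where the induction hypothesis
applies. If it lies inside, then every edge touching it has both ends in
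$\widehat W$. Both recursions then continue in $W_j$ from vertices of
$\widehat W$, and the hypothesis applies again.
\end{proof}

\subsection{The metastate average}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We interpolate between $\Lambda$ and $\Delta$ in such a way that the critical
droplet feels at most two of the varying weights at a time. We may assume that
$m$ is large.

Let $G$ be the dual of $\Lambda$, and let $uv$ be the edge dual to $e$. Let $Z$
be the set of plaquettes outside $\Delta$ that share a bond with it, so that
$|Z|\le4m$. Add a vertex $o$ and join it to each $x\in Z$ by an edge of weight
$t|\xi_x|$, where the $\xi_x$ are independent standard Gaussians. Define $f_t$,
$b_t$ and $\Gamma_t$ by Eq.~\eqref{cavity} in this graph.

At $t=0$ the parity constraints on $Z$ disappear and the bonds of $\Delta$
decouple from the rest. So $b_0$ equals $b^\Delta$, the value of $b$ for
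$\Delta$ with free boundaries. If neither of the two minimizers uses an edge at
$o$, then $b_t$ equals $b^\Lambda$, the value for $\Lambda$.

For fixed $t>0$, consider instead the Gaussian weights $t\xi_x$, conditioned on
an even number of them being negative. This event has probability $1/2$. We can
make these weights positive by reversing the weights on an edge set with empty
boundary that avoids $e$ and is chosen using only the $\xi_x$. The reversal
preserves $\Gamma_t$, all differences of $f_t$, and the law of the lattice
weights. Theorem~\ref{thm:droplet} and Lemma~\ref{lem:gauss} therefore apply to
our model, at the cost of a factor $2$. In particular,
\begin{equation}
\PP(\Gamma_t\text{ visits }o)\le Cm^{-\alpha}.
\label{open}
\end{equation}

Let $Y_t$ be the maximum of $|f_t(B\sd\{x,x'\})-f_t(B)|$ over distinct
$x,x'\in Z$ and over $B=\emptyset$ or $\{u,v\}$. Effective resistances in a
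lattice square of side $m+1$ are at most $C\log m$, and this remains true after
deleting one edge. So $x$ and $x'$ are joined by a unit flow on lattice edges
with $\sum\varphi^2\le C\log m$. Lemma~\ref{lem:gauss} and a union bound give
\begin{equation}
\EE Y_t^2\le C\log^2m .
\label{Y}
\end{equation}

If one of the two minimizers uses the edge $ox$, then by parity it uses another
edge $ox'$. Deleting both shows that $t|\xi_x|\le Y_t$. The function $b_t$ is
continuous and piecewise linear. Its derivative is a signed sum of the $|\xi_x|$
over the edges $ox$ of $\Gamma_t$, and there are at most two of these because
$\Gamma_t$ is a simple path. Thus, for almost every $t$,
\[
\Bigl|\frac{db_t}{dt}\Bigr|\le
2\min\Bigl(\max_x|\xi_x|,\ \frac{Y_t}{t}\Bigr)\,1_{\{\Gamma_t\text{ visits }o\}} .
\]
By Eqs.~\eqref{open} and \eqref{Y} and the Cauchy-Schwarz inequality, the right
side has mean at most $Cm^{-\alpha/2}(\log m)/(1+t)$. Integrating,
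\[
\EE|b_{m^3}-b^\Delta|\le Cm^{-\alpha/2}\log^2m .
\]
At $t=m^3$, an edge at $o$ can be used only if $\min_x|\xi_x|\le m^{-2}$ or
$Y_t\ge m$. So $\PP(b_{m^3}\ne b^\Lambda)\le C/m$. The coupling $J_e$ is
independent of $(b^\Lambda,b^\Delta)$ and has density less than $1$. By
Eq.~\eqref{sign},
\[
\PP(s_e^\Lambda\ne s_e^\Delta)\le\EE\min(1,|b^\Lambda-b^\Delta|)
\le Cm^{-\alpha/2}\log^2m+C/m .
\]
This proves Eq.~\eqref{local} for any $\lambda<\min(\alpha/2,1)$.

Now take $\Delta$ to be the inner region. Since $s_e^\Delta$ depends only on the
inner bonds,
\[
\Cm\ge\EE[s_e^\Delta s_e^\Lambda]=1-2\PP(s_e^\Lambda\ne s_e^\Delta),
\]
which gives Eq.~\eqref{main}.

By Eq.~\eqref{local}, $s_e^\Lambda$ converges in probability as $\Lambda$
exhausts the plane, to a limit $s_e$ that does not depend on the sequence of
rectangles. The limit is therefore covariant under lattice symmetries, as well
as under gauge transformations. Also $\Cm(M,L)$ converges, to $1-q$ say.

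The lower bound on $q$ is a gauge argument, in the spirit of Chatterjee's bound
\cite{Chatterjee}. For each bond $e$, let $\psi_e$ be the sign of the
conditional mean of $s_e$ given the bonds of an $M\times M$ square with $e$ on
its central plaquette. Break ties by the sign of $J_e$. Then $\psi_e$ is gauge
covariant and $\PP(\psi_e\ne s_e)=q/2$.

Take a square circuit of $16M$ bonds. Reverse the couplings crossed by a dual
half-line that starts at a plaquette next to its center. On the $M\times M$
square of each bond of the circuit this is a gauge transformation, so it
reverses $\prod\psi_e$. That product is thus $-1$ with probability $1/2$, whereas
$\prod s_e=1$. Hence $16M\cdot q/2\ge1/2$.
\end{proof}

\subsection{Other boundary conditions}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $S$ be any random configuration on $\Lambda$ that minimizes the energy given
its own boundary spins, and put $w_{ij}=J_{ij}S_iS_j$. Then $w$ lies in the
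convex cone $\mathcal K$ of couplings for which flipping interior spins cannot
lower the energy of the all-plus configuration. By gauge symmetry, $\mathcal K$
has Gaussian measure $2^{-(L-2)^2}$. Summing over the possible values of $S$
shows that the law of $w$ has density at most $2^{L^2}$ relative to the Gaussian
measure. Its relative entropy with respect to the Gaussian measure conditioned
on $\mathcal K$ is therefore at most $4L\log2$.

For a standard Gaussian measure conditioned on a convex set, Talagrand's
inequality \cite{transport} bounds the squared quadratic Wasserstein distance by
twice the relative entropy. Apply it to $w$ and to the corresponding vector $w'$
of the free ground state. By the triangle inequality their laws can be coupled
so that
\begin{equation}
\EE\sum_e(w_e-w'_e)^2\le CL .
\label{W2}
\end{equation}

Let $m\le L^{1/7}$ be even and large. For each bond $e=\langle ij\rangle$ at
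distance more than $m$ from the boundary, choose an $m\times m$ square
$\Delta_e$ with $e$ on its central plaquette, in a translation covariant way.
Let $h_e(w)$ be the least energy of $\Delta_e$ with couplings $w$ when the spins
at $i$ and $j$ are opposite, minus the least energy when they are equal. Then
$h_e(w)<0$ exactly when $S_iS_j\ne s_e^{\Delta_e}$.

The quantity $|h_e|$ is gauge invariant and equals $2|J_e+b^{\Delta_e}|$.
Together with Eq.~\eqref{local}, this gives
$\PP(h_e(w')\le1/m)\le Cm^{-\lambda}$. Moreover
\[
|h_e(w)-h_e(w')|^2\le Cm^2\sum_{e'\in\Delta_e}(w_{e'}-w'_{e'})^2 .
\]
By Eq.~\eqref{W2}, the mean of the right side, averaged over $e$, is at most
$Cm^4/L$. Markov's inequality now yields
\begin{equation}
\text{average over $e$ of }\ \PP(S_iS_j\ne s_e^{\Delta_e})
\le Cm^{-\lambda}+Cm^6/L\le Cm^{-\lambda}.
\label{avg}
\end{equation}

For the first claim, let $S$ be the ground state for a boundary condition that
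maximizes $\delta(\tau)$, and take $m$ of order $L^{1/7}$. Combine
Eqs.~\eqref{local} and \eqref{avg}, noting that the omitted bonds form a
fraction at most $Cm/L$.

For the second claim, let $S$ be the periodic ground state. By translation
invariance, Eq.~\eqref{avg} then holds for each bond separately. Take $m$ of
order $M^{1/7}$ and argue as for Eq.~\eqref{main}.
\end{proof}

\section{Conclusions}
\label{sec:conclusions}

For the Gaussian spin glass in two dimensions at zero temperature, the influence
of the outer bonds on the central correlations decays at least as fast as a
power of the inner size. This holds for free and periodic boundaries, and it
includes the case $L=2M$ simulated in Ref.~\cite{HY}. When the free boundary is
sent to infinity first, the influence is bounded on both sides:
\[
\frac1{16M}\le 1-\Cm(M,\infty)\le\frac{C}{M^{\lambda}} .
\]

The exponent produced by the proof is very small, because the probability in
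Lemma~\ref{lem:straight} is. We have not shown that an exact decay exponent
exists, so the measured value $0.70\pm0.02$ and the proposed value
$2-d_\mathrm{f}$ remain unproved. Theorem~\ref{thm:all} also leaves room for
infinite-volume ground states that are selected by bond-dependent boundary
conditions and differ from the one found here on a set of bonds of zero density.

Lemmas~\ref{lem:law} and \ref{lem:gauss} hold for joins on any graph. Planarity
enters in the passage from spins to joins and in the use of circuits, so the
three-dimensional problem will need a different approach.

\begin{thebibliography}{99}
\bibitem{EA} S.~F. Edwards and P.~W. Anderson, J. Phys. F \textbf{5}, 965 (1975).
\bibitem{FH} D.~S. Fisher and D.~A. Huse, Phys. Rev. Lett. \textbf{56}, 1601
(1986).
\bibitem{Parisi} G. Parisi, Phys. Rev. Lett. \textbf{43}, 1754 (1979).
\bibitem{AW} M. Aizenman and J. Wehr, Commun. Math. Phys. \textbf{130}, 489
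(1990).
\bibitem{NS97} C.~M. Newman and D.~L. Stein, Phys. Rev. E \textbf{55}, 5194
(1997).
\bibitem{PY} M. Palassini and A.~P. Young, Phys. Rev. B \textbf{60}, R9919
(1999).
\bibitem{Middleton} A.~A. Middleton, Phys. Rev. Lett. \textbf{83}, 1672 (1999).
\bibitem{HY} A.~K. Hartmann and A.~P. Young, \emph{Metastate analysis of the
ground states of two-dimensional Ising spin glasses}, arXiv:2303.16192.
\bibitem{NS01} C.~M. Newman and D.~L. Stein, Commun. Math. Phys. \textbf{224},
205 (2001).
\bibitem{ADNS} L.-P. Arguin, M. Damron, C.~M. Newman, and D.~L. Stein, Commun.
Math. Phys. \textbf{300}, 641 (2010).
\bibitem{NS25} C.~M. Newman and D.~L. Stein, \emph{Ground state excitations and
energy fluctuations in short-range spin glasses}, arXiv:2510.27507.
\bibitem{NS26} C.~M. Newman and D.~L. Stein, \emph{Absence of
$\sigma$-criticality in short-range spin glasses}, arXiv:2611.31584.
\bibitem{Chatterjee} S. Chatterjee, \emph{Spin glass phase at zero temperature
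in the Edwards-Anderson model}, arXiv:2301.04112.
\bibitem{Bieche} I. Bieche, R. Maynard, R. Rammal, and J.~P. Uhry, J. Phys. A
\textbf{13}, 2553 (1980).
\bibitem{CLE} Y.~J. Chu and T.~H. Liu, Sci. Sinica \textbf{14}, 1396 (1965);
J. Edmonds, J. Res. Natl. Bur. Stand. \textbf{71B}, 233 (1967). The algorithm
was found independently by F. Bock.
\bibitem{RS} G. Ray and A. Sen, \emph{Minimal spanning arborescence},
arXiv:2401.13238.
\bibitem{EJ} J. Edmonds and E.~L. Johnson, Math. Program. \textbf{5}, 88 (1973).
\bibitem{Sebo} A. Seb\H{o}, J. Combin. Theory Ser. B \textbf{49}, 10 (1990).
\bibitem{Sabot} C. Sabot, Probab. Theory Relat. Fields \textbf{151}, 297 (2011).
\bibitem{Wilson} D.~B. Wilson, in \emph{Proceedings of the 28th ACM Symposium on
Theory of Computing} (1996), p.~296.
\bibitem{transport} M. Talagrand, Geom. Funct. Anal. \textbf{6}, 587 (1996). For
uniformly log-concave measures see D. Cordero-Erausquin, Arch. Ration. Mech.
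Anal. \textbf{161}, 257 (2002).
\end{thebibliography}

\end{document}
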